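# The number of real zeros of Fekete polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baker and Montgomery predicted that the Fekete polynomial $F_d$ has $\asymp\log\log|d|$ zeros in $(0,1)$ for almost all fundamental discriminants $d$. We prove an unconditional asymptotic formula for the number of these zeros. Its order is $\log|d|$, and the leading coefficient is an explicit functional of the Euler product of $L(s,\chi_d)$ on the critical line. Consequently, the number of zeros divided by $\log|d|$ has a non-degenerate limiting distribution, given in terms of critical multiplicative chaos.

## 1. Introduction

A polynomial of degree $N$ with independent random signs as coefficients typically has about $\frac1{2\pi}\log N$ zeros in $(0,1)$. Much less is known when the signs come from arithmetic. The basic example is the Fekete polynomial
$$F_d(z)=\sum_{m=1}^{|d|-1}\chi_d(m)z^m$$
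of a fundamental discriminant $d$. The Mellin transform of $F_d(e^{-w})/(1-e^{-|d|w})$ is $\Gamma(s)L(s,\chi_d)$, so positivity of $F_d$ on $(0,1)$ excludes zeros of $L(s,\chi_d)$ there. Fekete hoped for such positivity, and Pólya showed that it often fails.

### 1.1. The Baker–Montgomery conjecture for Fekete polynomials

Let $Z(d)$ be the number of zeros of $F_d$ in $(0,1)$, with multiplicity. Baker and Montgomery [BM] proved that $Z(d)\to\infty$ along almost all $d$, and made the following prediction (see also [CGPS]).

**Conjecture 1.1.** *For almost all fundamental discriminants, $Z(d)\asymp\log\log|d|$.*

Klurman, Lamzouri and Munsch [KLM] obtained $Z(d)\gg\log_2|d|/\log_4|d|$ for almost all $d$, where $\log_k$ is the iterated logarithm. They also found $x^{1-\varepsilon}$ discriminants $|d|\le x$ with $Z(d)\ll x^{1/4+\varepsilon}$. The bound $Z(d)\ll\sqrt{|d|}$ holds for all $d$ by [BEK]. The lower bounds of [BM] and [KLM] come from the real zeros of $L'(s,\chi_d)$ in $[1/2,1]$. Lamzouri and Nath [LN] showed that there are typically only $O(\log_2|d|\log_3|d|)$ of those.

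We determine $Z(d)$ asymptotically. Put $P_y(t,\chi)=\prod_{p\le y}(1-\chi(p)p^{-1/2-it})^{-1}$ and
$$\kappa_y(\chi)=\frac1\pi\left(\frac{\int_0^\infty t^2|P_y(t,\chi)|^2\operatorname{sech}(\pi t)\,dt}{\int_0^\infty|P_y(t,\chi)|^2\operatorname{sech}(\pi t)\,dt}\right)^{1/2}.$$
Replacing $P_y$ by $1$ gives the constant $1/(2\pi)$ for independent signs.

**Theorem 1.2.** *For every $\varepsilon>0$, with $d$ running over fundamental discriminants,*
$$\lim_{y\to\infty}\limsup_{X\to\infty}\frac1X\#\left\{|d|\le X:\left|\frac{Z(d)}{\log|d|}-\kappa_y(\chi_d)\right|>\varepsilon\right\}=0.$$

Let the $\mathbb Y(p)\in\{0,\pm1\}$ be independent and symmetric, with $\mathbb P(\mathbb Y(p)=0)=1/(p+1)$. We shall see that $\frac{\sqrt{\log\log y}}{\log y}|P_y(t,\mathbb Y)|^2dt$ converges in probability to a random measure $\mu$ on $(0,\infty)$, a critical multiplicative chaos.

**Corollary 1.3.** *The ratio $Z(d)/\log|d|$ converges in distribution to*
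$$\kappa=\frac1\pi\left(\frac{\int t^2\operatorname{sech}(\pi t)\,d\mu}{\int\operatorname{sech}(\pi t)\,d\mu}\right)^{1/2}.\tag{1.1}$$
*Almost surely $0<\kappa<\infty$, and $\kappa$ is not constant. In particular, if $h(d)\to\infty$, then $\log|d|/h(d)\le Z(d)\le h(d)\log|d|$ for almost all $d$, and Conjecture 1.1 is false.*

The substitution $z=\exp(-e^{-u})$ turns $F_d$ into the Fourier transform $G(u)$ of $\Gamma(\frac12+it)L(\frac12+it,\chi_d)$. The $L^2$ mass of $L$ lies on a sparse set with almost no additive relations. For fixed $d$ and random $u$, this makes $G(u+\cdot)$ nearly Gaussian, and Rice's formula gives (1.1).

The main difficulty is the upper bound, since a single unit interval of $u$ might contain $\log|d|$ zeros. Fourth moments, the highest available, just fail to exclude this, and their twisted form is unavailable near $u=\frac12\log|d|$. We use instead the exceptionally high, steep peaks of $|L(\frac12+it,\chi_d)|$. A cluster of zeros forces cancellation at many frequencies at once. A steep peak produces a wave whose amplitude varies very slowly with $u$, and the neighbouring frequencies can cancel it only for very few $u$.

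Several ideas are borrowed.

- The role of critical chaos and barrier events in such sums is due to Harper [H1], as is their transfer to characters by polynomial approximation [H2]. See also [H3].
- The branching structure and the Gaussian coupling of Euler products come from [ABH] and [SW].
- Gaussian limits with chaotic variance were proved for Steinhaus random multiplicative functions in [GW].
- The principle that an independent spectrum forces Gaussian behaviour goes back to Salem–Zygmund and Foiaş–Strătilă.

### Notation

Throughout, $X$ is large, $\ell=\log X$, $\log\ell\le U\le\ell$ and $n=\lceil\log U\rceil$. A quantity is *negligible* if it is $O_A(U^{-A})$ for every $A$. The positive constants $c,C$ may change from line to line.

Fix an even function $\psi$ and a function $\eta$ with
$$1_{[-1/4,1/4]}\le\psi\le1_{[-1/2,1/2]},\qquad 1_{(-\infty,3]}\le\eta\le1_{(-\infty,4]},$$
whose $k$-th derivatives are bounded by $C^kk!^2$. Then $\varphi(t)=\int\psi(v)e^{itv}dv$ is $O(e^{-c\sqrt{|t|}})$ for $|\operatorname{Im}t|\le1$. For completely multiplicative $\chi$ with values in $\{0,\pm1\}$, put
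$$E_r(t)=\prod_{\log p\le e^r}\Big(1-\frac{\chi(p)}{p^{1/2+it}}\Big)^{-1},\qquad S_r(t)=2\log|E_r(t)|-2r,$$
$$\mathfrak m_r(t)=2\pi|E_r(t)|^2\prod_{\log p\le e^r}\Big(1-\frac1p\Big)\asymp e^{r+S_r(t)}.$$
For $u+H/2\le U$ let
$$D_{u,H}(t)=\sum_m\frac{\chi(m)}{m^{1/2+it}}\psi\Big(\frac{\log m-u}H\Big)=\frac H{2\pi}\int E_n(x)\varphi(H(x-t))e^{i(x-t)u}dx.\tag{1.2}$$
Finally, $\rho(t,t')=\log^+(1/|t-t'|)$.

### Organization of the paper

Section 2 compares the characters with a random model, which is studied in Section 3. Section 4 excludes large clusters of zeros. Section 5 describes the local structure of $G$, and Section 6 counts the zeros.

## 2. Mean values with quadratic characters

Let $\mathbb X$ be completely multiplicative, with independent symmetric values $\mathbb X(p)\in\{0,\pm1\}$ and $\mathbb P(\mathbb X(p)=0)=1/p$. We write $\mathbb P,\mathbb E$ when $\chi=\mathbb X$.

We also enlarge the family of characters. Choose a non-square integer $d$ with probability proportional to $e^{-\pi d^2/X^2}$. Put $\chi(p)=(\frac dp)$ for odd $p$, and let $\chi(2)$ be an independent copy of $\mathbb X(2)$. We write $\mathbb P_X,\mathbb E_X$ for this law. Each $\chi_d$ with $d$ fundamental and $X<|d|\le2X$ has probability $\gg1/X$. By Poisson summation,
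$$\mathbb E_X\chi(m)=\mathbb E\,\mathbb X(m)+O(X^{-1/2})\qquad(m\le X/\ell).\tag{2.1}$$

Armon [Ar] proved that the sum of $|\sum_{m\le x}(\frac Dm)|^2$ over non-square discriminants $|D|\le X$ is $O(Xx\log X)$. With $D=4d$, and with (2.1) for $x\le X^{1/3}$, this gives $\mathbb E_X|\sum_{m\le x}\chi(m)|^2\ll x\log2x$. After discarding an event of probability $o(1)$, we may therefore assume that
$$\int_1^\infty\Big|\sum_{m\le x}\chi(m)\Big|\frac{dx}{x^{3/2}(\log2x)^2}\le\log\ell.\tag{2.2}$$

**Lemma 2.1.** *Assume (2.2), and let $H\ge1$. Then $D_{u_0,H}(t)\ll U^3(1+|t|)$. If $f$ is holomorphic and $f(t)\ll U^{O(1)}(1+|t|)^{-3}$ on $|\operatorname{Im}t|\le1/4$, then*
$$\int L(\tfrac12+it,\chi)f(t)e^{itu}dt\ll U^{O(1)}\qquad(|u|\le U).$$
*If also $|u-u_0|\le H/4-\sqrt U$, replacing $L$ by $D_{u_0,H}$ changes the integral negligibly.*

*Proof.* The integral is $\sum\chi(m)m^{-1/2}F(u-\log m)$, where $|F(v)|+|F'(v)|\ll U^{O(1)}e^{-|v|/4}$. All three claims follow by partial summation. ∎

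Let $k\in\{0,1,2\}$ and $\mathcal A=\prod_{j\le2k}D_{u_j,H_j}(t_j)$, where $1\le H_j\le U$ and $u_j+H_j/2\le\log N\le U$. We allow $\psi'$ in place of $\psi$. For $g\ge\ell^{0.99}$, we say that $\mathcal A$ has *room $g$* if either

1. $N^{2k}\le Xe^{-g}$, or
2. $N^k\le Xe^{-g}$, $H_j\ge\ell^{0.7}$ and $\ell^{-0.1}\le(-1)^jt_j\le\ell^2$ for all $j$.

**Lemma 2.2.** *If $\mathcal A$ has room $g$, and $q\le e^{cg}$ has squarefree part $q_0$, then*
$$\mathbb E_X[\chi(q)\mathcal A]=\mathbb E[\mathbb X(q)\mathcal A]+O\big(C^{\omega(q)}q_0^{-1/2}\exp(-\ell^{1/5})\big).$$

*Proof.* The first case follows from (2.1). In the second we use the Poisson formula of [So], removing the squares as in [SS]. For odd $m$,
$$\frac1X\sum_de^{-\pi d^2/X^2}\Big(\frac dm\Big)=\frac1m\sum_ae^{-\pi a^2X^2/m^2}G_a(m),$$
where $G_a$ is the multiplicative Gauss sum evaluated in [So, Lemma 2.3]. The term $a=0$ is $\mathbb E\,\mathbb X(m)$. For squarefree $b$, that evaluation gives
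$$m^{w-1}\sum_{j\ge1}G_{bj^2}(m)j^{-2w}=\zeta(2w)h_{b,w}(m),$$
where $h_{b,w}$ is multiplicative, with the following values at $p^\beta$ for $\beta\ge1$.

| | $\beta$ odd | $\beta$ even |
|---|---|---|
| $p\nmid b$ | $(\frac bp)(1-p^{-2w})p^{w-1/2}$ | $1-1/p$ |
| $p\mid b$ | $0$ | $1-p^{2w-1}$ |

Thus the terms $a\ne0$ contribute
$$\sum_b\frac1{4\pi i}\int_{(1+1/\ell)}\pi^{-w/2}\Gamma(w/2)\zeta(2w)(|b|X)^{-w}h_{b,w}(m)\,dw.$$
For $b=1$, move the line to $\operatorname{Re}w=\sigma:=\ell^{-3/4}$. The residue at $w=1/2$ is $\frac14\pi^{-1/4}\Gamma(\frac14)X^{-1/2}\prod_{p\mid m}(1-1/p)$. Up to $O(2^{\omega(m)}/X)$, this is the contribution of square $d$, so it disappears when they are removed.

Set $h_{b,w}(2^\beta)=\mathbb E\,\mathbb X(2^\beta)$ and $m=qm_1\cdots m_{2k}$. The errors so far total $O(q\ell^C(N^k/X+X^{-1/2}))$. Apply Mellin inversion in each $m_j$. The transforms of the weights satisfy
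$$\widetilde\psi_j(s)\ll\ell N^{\operatorname{Re}s}\exp\big(-c\sqrt{H_j|\operatorname{Im}s-t_j|}\big)\qquad(0\le\operatorname{Re}s\le3).$$
The Dirichlet series that appears is
$$\sum_{m_j}h_{b,w}(m)\prod_jm_j^{-1/2-s_j}=\mathcal Y\prod_jL\big(1+s_j-w,(\tfrac{4b}\cdot)\big),$$
where $\mathcal Y$ is an Euler product.

For $b\ne1$, take $\operatorname{Re}s_j=1/2+2/\ell$. The factors of $\mathcal Y$ at $p\nmid q$ are $1+O(p^{-1-1/\ell})$, so $\mathcal Y\ll(q\ell)^C$. Shen and Stucky [SS, Proposition 1.3] prove that
$$\sum_{K<|D|\le2K}\Big|\sum_m\frac{\chi_D(m)}{m^{1/2+it}}W\Big(\frac mR\Big)\Big|^4\ll(1+|t|)^2\Big(K+R^2\log\Big(2+\frac{R^2}K\Big)\Big)\log^6(2+KR).$$
Here $D$ is fundamental and $W$ generates a smooth dyadic partition of unity. The approximate functional equation then gives
$$\sum_{b\ne1}|b|^{-1-1/\ell}\big|L(\tfrac12+\tfrac1\ell+it,(\tfrac{4b}\cdot))\big|^4\ll(\ell(1+|t|))^C.$$
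Hence these $b$ contribute $O((q\ell)^CN^k/X)=O(e^{-g/2})$.

For $b=1$ and $\operatorname{Re}s_j\ge1/\ell$, the table gives $\mathcal Y\ll\ell^CC^{\omega(q)}q_0^{\sigma-1/2}$. Move every $s_j$ to $\operatorname{Re}s_j=1/\ell$. Each variable contributes either an integral of size $(\ell(1+|w|))^C$, or a residue of size $|\widetilde\psi_j(w)|\ll\ell N^\sigma$. By the sign condition, $|\operatorname{Im}w-t_j|\ge\ell^{-0.1}$ for at least $k$ indices. For those indices $\widetilde\psi_j(w)\ll\ell\exp(\ell^{1/4}-c\ell^{0.3})\ll1$. The total is therefore $O(\ell^CC^{\omega(q)}q_0^{-1/2}(qN^k/X)^\sigma)$, which suffices. ∎

We next replace $\chi(q)$ by general functions of Euler products.

**Lemma 2.3.** *Let $\mathcal A$ have room $g$. Let $n^4\le M\le\ell^{1/200}$, $r\le n$ and $M^{21}e^r\le g$. Let $Y$ be a vector of at most $M$ real or imaginary parts of values $\log E_{r_j}(t_j)$ with $r_j\le r$.*

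*(a) If $|\partial^\alpha\Psi|\le e^MM^{|\alpha|}\alpha!^2$ for all $\alpha$, then $\mathbb E_X[\mathcal A\Psi(Y)]=\mathbb E[\mathcal A\Psi(Y)]+O(e^{-M})$.*

*(b) If $\mathcal A\ge0$ and $0\le\Psi\le e^M$, then $\mathbb E_X[\mathcal A\Psi(Y)]\le\mathbb E[\mathcal A\Psi^+(Y)]+O(e^{-M})$. Here $\Psi^+$ is the supremum of $\Psi$ over the neighbourhood of radius $M^{-1/2}$ in the sup norm.*

*Proof.* In the model, $\|\mathcal A\|_2\le U^{O(1)}$ by (1.2), and $\|Y_j\|_K\ll n\sqrt K$ by Khintchine's inequality. Also $|\mathcal A|\le1+\sum_j|D_{u_j,H_j}(t_j)|^{2k}$, and Lemma 2.2 applies to each of these terms.

Multiply $\Psi$ by $\prod_j\psi(Y_j/M^2)$. The error is at most the polynomial $e^M\sum_j(4Y_j/M^2)^{2M}$. The new function has Fourier transform
$$O\Big(e^{CM\log M}\prod_je^{-c\sqrt{|\xi_j|/M}}\Big),$$
so we may restrict to $|\xi_j|\le M^6$. Replace $e^{i\xi\cdot Y}$ by its Taylor polynomial of degree less than $K=2M^{20}$. The error is at most the polynomial $(\xi\cdot Y)^K/K!$. In the model, the two error polynomials have $L^2$ norms $O(e^{-2M})$ and $O(e^{-K})$.

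It remains to apply Lemma 2.2 to all these polynomials. Each $Y_j$ has the form $\sum(a_p\chi(p)+b_p\chi(p^2))$ with $a_p\ll p^{-1/2}$ and $b_p\ll1/p$. For $i\le K$ we thus have $(\xi\cdot Y)^i=\sum c_q\chi(q)$, with $q\le e^{cg}$, $\omega(q)\le K$ and $|c_q|\le(CM^7K)^Kq^{-1/2}$. Hence $\sum|c_q|C^{\omega(q)}q_0^{-1/2}\le\exp(\ell^{1/6})$, which proves (a).

For (b), convolution with a product of rescaled copies of $\psi$ gives a function between $\Psi$ and $\Psi^+$ to which (a) applies. ∎

We record two complements. First, take moments of order $2\lceil n^{3/2}\rceil$, and use (2.1) and Sobolev's inequality. Outside an event of negligible probability for $\mathbb P_X$ or $\mathbb P$, we obtain
$$|\log E_r(t)|\le n^2,\qquad|\partial_t\log E_r(t)|\le ne^r\qquad(|t|\le U^2)\tag{2.3}$$
for all integers $0\le r\le n-3\log n$. We always discard this event. By *transfer* we mean an application of Lemma 2.3, with $M=n^4$ unless stated otherwise. In (b), the bound $\Psi\le e^M$ will follow from (2.3). Passing to $\Psi^+$ will only shift thresholds by $O(1)$ and multiply exponentials by $O(1)$.

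Second, let $U=\ell$, and apply (b) with $\mathcal A=1$ and $M=\lfloor\ell^{1/200}\rfloor$ on a grid of mesh $\ell^{-1/400}$. Strassen's theorem and (2.3) give a coupling of $\chi$ and $\mathbb X$ such that, with probability $1-o(1)$,
$$|\log E_r(t;\chi)-\log E_r(t;\mathbb X)|\le\ell^{-c}\qquad(r\le4\sqrt n,\ |t|\le e^{\sqrt n}).\tag{2.4}$$

## 3. The random Euler product

Let $\mathcal F_r$ be generated by the $\mathbb X(p)$ with $\log p\le e^r$. The prime number theorem gives
$$\sum_{e^r<\log p\le e^{r'}}p^{-1-it}=\int_{e^r}^{e^{r'}}e^{-itv}\frac{dv}v+O\big((1+|t|)\exp(-ce^{r/2})\big),\tag{3.1}$$
and the integral is $O(e^{-r}/|t|)$. For bounded $\beta_1,\dots,\beta_k$ and $k\ll\sqrt p$, Taylor's formula gives
$$\log\mathbb E\prod_j\Big|1-\frac{\mathbb X(p)}{p^{1/2+it_j}}\Big|^{-2\beta_j}=\frac{2(\sum\beta_j\cos(t_j\log p))^2+\sum\beta_j\cos(2t_j\log p)}p+O\Big(\frac{k^3}{p^{3/2}}\Big).\tag{3.2}$$
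For fixed $k$, $r_j\le n$, $\tau\le1$ and $t_j\in[\tau,U^2]$, we deduce the *tree rule*
$$\log\mathbb E\exp\sum_j\beta_jS_{r_j}(t_j)=\sum_{i,j}\beta_i\beta_j\min(r_i,r_j,\rho(t_i,t_j))-2\sum_j\beta_jr_j+O\Big(\log\frac n\tau\Big).\tag{3.3}$$
This is the formula for a branching random walk with $N(-2,2)$ steps, in which the paths of $t$ and $t'$ separate at time $\rho(t,t')$. A step carrying total exponent $\beta$ contributes $e^{\beta^2-2\beta}$, and distinct steps contribute independently.

Suppose that we tilt $\mathbb P$ by $|E_r(t)|^2$, and that $r_0\ge3\log(n/\tau)$. The primes remain independent. By (3.1), the steps of $S_j(t)$ for $r_0<j\le r$ have mean $O(n^{-3})$ and variance $2+O(n^{-3})$. The Berry–Esseen bound in Wasserstein distance therefore couples $S_{r_0+j}(t)-S_{r_0}(t)$ to a walk $\mathcal W_j$ with $N(0,2)$ steps. The error is at most $1$ outside an event of negligible probability. We use the standard ballot estimates
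$$\mathbb P\big(\max_{j\le k}\mathcal W_j\le a\big)\ll\frac a{\sqrt k},\qquad\mathbb P\big(\max_{j\le k}\mathcal W_j\le a,\ \mathcal W_k\ge-a\big)\asymp\frac{a^3}{k^{3/2}}\qquad(1\le a\le\sqrt k).\tag{3.4}$$

**Lemma 3.1.** *Let $U^{0.9}\le e^r\le u/n^2$, $u\le2U/3$ and $U^{-0.1}\le t_0\le U^{3/2}$. Let $\omega$ be an $\mathcal F_r$-measurable function with Fourier transform supported in $[-u/2,u/2]$, and with $|\omega(t)|\le U^{O(1)}\exp(-\sqrt{U^{0.6}|t-t_0|})$. Then, up to an error negligible in $L^4$,*
$$\mathbb E\Big[\Big|\int E_n(t)\omega(t)e^{itu}dt\Big|^2\,\Big|\,\mathcal F_r\Big]=(1+O(U^{-0.1}))\int|\omega|^2\mathfrak m_r\,dt.$$

*Proof.* The range $|t-t_0|>U^{-1/2}$ may be removed or restored at negligible cost. Put $R=E_n/E_r$. In the remaining range, (3.1) gives
$$\mathbb E\,R(t)\overline{R(t')}=(1+O(U^{-0.8}))\sum\nolimits'm^{-1-i(t-t')},$$
where $m$ is composed of primes with $e^r<\log p\le e^n$. Since $\sum'1/m\ll Ue^{-r}$, the error term is acceptable by Cauchy–Schwarz.

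The main term is $\sum'm^{-1}|K(u-\log m)|^2$, with $K(x)=\int E_r\omega e^{itx}dt$. The function $K$ vanishes for $x<-u/2$. Moving to $\operatorname{Im}t=e^{-r}$ shows that its fixed moments are $O(U^C\exp(-(x-u/2)e^{-r}))$ for $x\ge3u/4$. So only $u/4\le\log m\le3u/2$ matters. There the fundamental lemma of the sieve shows that the $m$ have density $\prod_{\log p\le e^r}(1-1/p)$, with negligible error. Partial summation and Plancherel's theorem finish the proof. ∎

**Lemma 3.2.** *Let $3\log n\le r_0\le n$ and $\Xi=\int\Psi_\alpha\,d\lambda(\alpha)$, where $\lambda$ is a finite complex measure. Suppose that $\Psi_\alpha$ is a $C^2$ function of $O(n)$ values $\log E_r(t)$, with integers $r\le n$, $|t-t_\alpha|\le e^{-r_0}$ and $|t_\alpha|\le U^2$. Let $\Psi^*_\alpha$ bound its first and second derivatives within distance $1$ of its argument. Then*
$$\mathbb E\big|\Xi-\mathbb E[\Xi\mid\mathcal F_{r_0}]\big|^2\ll n^C\iint\mathbb E[\Psi^*_\alpha\Psi^*_{\alpha'}]\min\Big(1,\frac{e^{-r_0}}{|t_\alpha-t_{\alpha'}|}\Big)d|\lambda|(\alpha)\,d|\lambda|(\alpha').$$

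*Proof.* By the Efron–Stein inequality, the left side is at most $\sum_{\log p>e^{r_0}}\mathbb E|\Xi-\Xi^{(p)}|^2$, where $\Xi^{(p)}$ has $\mathbb X(p)$ replaced by $0$. For $e^{r-1}<\log p\le e^r$, Taylor's formula gives
$$\Xi-\Xi^{(p)}=\frac{\mathbb X(p)}{\sqrt p}\sum_\pm\int\sum_jc^\pm_{\alpha,j,r}\,p^{\pm it_{\alpha,j}}\,d\lambda+O\Big(\frac{n^2}p\int\Psi_\alpha^*\,d|\lambda|\Big).$$
The coefficients are $O(\Psi^*_\alpha)$ and do not depend on $p$. Treat each sign separately, square, bound $\mathbb X(p)^2$ by $1$, and sum over $p$ using (3.1). ∎

For real $r\ge1$ put $\mu_r=\sqrt r\,\mathfrak m_r(t)dt$ on $(0,\infty)$. This differs from the normalization in Section 1 by an asymptotically constant factor, which does not affect (1.1).

**Proposition 3.3.**

*(a) The measures $\mu_r$ converge vaguely, in probability, to an atomless measure $\mu$ of full support.*

*(b) For $j\ge2$ and $\lambda\ge1$, we have $\mathbb P(\mu_r([j,j+1])\notin[1/\lambda,\lambda])\ll(\log j)^C\lambda^{-1/4}+j^{-10}$.*

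*(c) As $\delta\to0$, $\mu_r((0,\delta])\to0$ in probability, uniformly in $r$.*

*Proof.* We use three known facts. Consider a Gaussian field with covariance $2\log(1/|t-t'|)$ plus a smooth function, and let $\Gamma_r$ be its mollification at scale $e^{-r}$.

- The measures $\sqrt r\exp(\Gamma_r-\frac12\operatorname{Var}\Gamma_r)dt$ converge in probability to an atomless measure of full support (see [Po, §2]).
- The same limit holds in law for any smooth Gaussian fields whose covariances differ from those of $\Gamma_r$ by $O(1)$, and by $o(1)$ uniformly away from the diagonal [JS, Theorem 1.1].
- The masses of a fixed interval have bounded moments of order $1/2$ ([DRSV] and Kahane's convexity inequality).

The moments of order $-1/2$ are also bounded. Indeed, the logarithm of the mass is tight and is a convex function of the field. Ehrhard's inequality then gives it a uniform Gaussian lower tail.

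Let $\mathsf B$ be a Brownian motion and $\Gamma_{k,r}(t)=2\int_{e^k}^{e^r}\cos(tv)v^{-1/2}d\mathsf B(v)$. Following [SW], cut the axis $v=\log p$ into blocks of length about $\exp(-v^{2/5})$. On each block, couple $\sum\mathbb X(p)p^{-1/2}$ to $\int v^{-1/2}d\mathsf B$ with mean error $O(e^{-c\sqrt v})$. Freezing $\cos(tv)$ on the blocks produces independent centred errors, which are controlled by the inequalities of Doob and Sobolev. Together with (3.1) for the prime squares, this gives
$$2\log\Big|\frac{E_r(t)}{E_k(t)}\Big|=\Gamma_{k,r}(t)+\int_{e^k}^{e^r}\cos(2tv)\frac{dv}v+\mathcal R_{k,r}(t),\qquad\mathbb E\sup_{r,\,|t|\le T}|\mathcal R_{k,r}|\ll T^2e^{-e^{k/3}}.\tag{3.5}$$

For each $k$, the first two facts give convergence in law of the measures built from $\Gamma_{k,r}$. These fields are independent of $\mathsf B|_{[0,e^k]}$. So the measures built from $\Gamma_{0,r}$ converge jointly with $\mathsf B|_{[0,e^k]}$, for every $k$. The limit is a function of $\mathsf B$, so the convergence holds in probability. Now (3.5) gives (a).

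For (b), take $k=\min(r,\lceil4\log\log(j+20)\rceil)$. The suprema of $|E_k|^{\pm2}$ on $[j,j+1]$ have mean $e^{O(k)}$. The covariance of $\Gamma_{k,r}$ there is $2\min(r,\rho)+O(k)$. Kahane's inequality bounds the moments of order $\pm1/2$ of its normalized mass by $e^{O(k)}$. Apply Markov's inequality and (3.5).

For (c), $\log|E_k(0)|$ has mean $k/2+O(1)$ and subgaussian fluctuations of size $\sqrt k$. The variation of $\log E_k$ on $[0,e^{1-k}]$ is bounded in $L^2$. So almost surely $|E_k|^2\ll e^{3k/2}$ there. Also $\Gamma_{k,r}(e^{-k}\,\cdot)$ has the law of $\Gamma_{0,r-k}$. Hence, with a random implied constant,
$$\mu_r([e^{-k},e^{1-k}])\ll e^{-k/2}\sqrt{k+1}\,Y_{k,r}\quad(k\le r),\qquad\mu_r((0,e^{-r}])\ll\sqrt r\,e^{-r/2},$$
where $\mathbb EY_{k,r}^{1/2}\ll1$. Sum over $k$. ∎

In particular $\kappa_y(\mathbb X)$ converges in probability to the variable $\kappa(\mathbb X)\in(0,\infty)$ defined by (1.1).

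## 4. Large clusters of zeros

Let $\gamma(t)$ be one of the three functions
$$\Gamma(\tfrac12+it),\qquad\Gamma(\tfrac12-it)\frac{\Gamma((\frac12+a+it)/2)}{\Gamma((\frac12+a-it)/2)}\quad(a=0,1).$$
For real $t$ we have $\gamma(-t)=\overline{\gamma(t)}$ and $|\gamma(t)|^2=\pi\operatorname{sech}\pi t$. Put
$$G(z)=\int L(\tfrac12+it,\chi)\gamma(t)e^{itz}dt\qquad(|\operatorname{Im}z|<\pi/2),$$
and let $N(u)$ count the zeros of $G$ in $[u,u+1]$. For $T\ge2$ and $t\in[T,2T]$, define
$$f_t(x)=\gamma(x)e^{(\pi/2-1/T)x}\varphi(x-t),\qquad g_t(u)=\int L(\tfrac12+ix,\chi)f_t(x)e^{ixu}dx.$$
Then $f_t(x)\ll|\varphi(x-t)|$, and $|f_t(x)|\asymp1$ for $|x-t|\le1$. Moreover
$$g_t(u)=\int\psi(v)e^{-itv}G\big(u+v-i(\pi/2-1/T)\big)dv.$$

Let $M_T(u)$ be the maximum of $|G|$ on the rectangle $|\operatorname{Re}z-u|\le2$, $|\operatorname{Im}z|\le\pi/2-1/(2T)$. Its Green function is $\gg1/T$ between any point of $[u,u+1]$ and any point in the last integral. The Poisson–Jensen formula therefore gives
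$$|g_t(u)|\le M_T(u)e^{-cN(u)/T}.\tag{4.1}$$

**Theorem 4.1.** *Let $K=\exp((\log\log\ell)^{11})$. With $\mathbb P_X$-probability $1-o(1)$,*
$$\int_{\frac12\log\ell-1}^{\ell/2+1}N(u)1_{N(u)>K}\,du=o(\ell).$$

Fix $U=2^{-j}\ell\ge\log\ell$, and let $\mathcal I=[U/4-3,U/2+3]$. In this section
$$\mathcal L=\lceil(\log n)^{10}\rceil,\qquad\Lambda=e^{\mathcal L},\qquad n'=n-\mathcal L,\qquad r_0=\lceil3\log n\rceil,$$
and $a\lesssim b$ means $a\le\Lambda^{O(1)}b$. For an integer $s$ with $C_0\mathcal L\le s\le n/5$, put
$$H=e^{n'-s},\qquad T=\Lambda^{C_1}e^{21s/4},\qquad P=e^{-n'-21s/4}.$$
We choose $C_1$ large, and then $C_0$ large. The exponents implicit in $\lesssim$ do not depend on them. Values of $\rho$ are rounded and truncated to $[r_0,n']$.

**Proposition 4.2.** *Outside an event of probability $O(\Lambda^{-1/2}+1_{U=\ell}(\log n)^{-3})$, the set of $u\in\mathcal I$ with $\sup_{T\le t\le2T}|g_t(u)|\le1$ has measure $\lesssim Ue^{-6s}$.*

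What matters is that $6>21/4$.

*Proof.* Put $S_r^\circ=S_r-S_{r_0}$ and $b_r=3\max(r-n'+s,0)$. Define
$$W_t=e^{-S_{r_0}(t)}\psi\Big(\frac{S_{r_0}(t)}{n^3}\Big)\eta\big(3s-S^\circ_{n'}(t)\big)\prod_{r_0<r\le n'}\eta\big(S_r^\circ(t)-b_r\big).$$
This weight selects paths that stay below $b_r$ and end near $3s$. The wave produced by such a peak is
$$A_t(u)=\frac{2\pi}HD_{u,H}(t)=\int E_n(x)\varphi(H(x-t))e^{i(x-t)u}dx.$$
In the model we may restrict this integral to $|x-t|\le n^3/H$.

**Step 1: first moments.** Where $W_t\ne0$, we have
$$\Theta_t:=\exp\Big(S^\circ_{n'}(t)-3s+\tfrac32\big(S_{n'}(t)-S_{n'-s}(t)-3s\big)\Big)\gg1,\qquad e^{b_r-S_r^\circ(t)}\gg1.$$
The tree rule gives $\mathbb E\Theta_t=n^{O(1)}P$. Inserting these factors, with $r=\rho=\rho(x,t)$, we obtain
$$\mathbb EW_t\ll n^CP,\qquad\mathbb E[W_t\mathfrak m_{n'}(x)]\ll n^CPe^{\rho+b_\rho}.\tag{4.2}$$
We claim that
$$\beta_t:=\int\mathbb E[W_t\mathfrak m_{n'}(x)]\varphi(H(x-t))^2dx=n^{O(1)}Pe^{3s}.\tag{4.3}$$
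The upper bound follows from (4.2). For the lower bound, restrict to $|x-t|\le e^{-n'}/n$, use (2.3), and tilt by $|E_{n'}(t)|^2$. Adding drift $3$ to the last $s$ steps costs $e^{-9s/4+O(1)}$ when the endpoints are prescribed within $O(1)$. Two applications of (3.4) with $a=1$ then prove (4.3). Put $\beta=\int_T^{2T}\beta_tdt$.

**Step 2: concentration.** Let $\Delta=n^{100}e^{n'}$ and $\Xi(u)=\int_T^{2T}W_t|A_t(u)|^2dt$. We show that
$$\mathbb E_X|\Xi(u)-\beta|^2\ll\Lambda^{-10}\beta^2\qquad(u\in\mathcal I,\ u\le\ell/2-\Delta).\tag{4.4}$$
The products that occur have room $\Delta$ if $U>\ell/10$, and room $\ell/2$ otherwise. By transfer, it suffices to work in the model.

The product $W_t\mathfrak m_{n'}(x)$ depends on $\mathcal F_{r_0}$ only through $e^{S_{r_0}(x)-S_{r_0}(t)}\psi(S_{r_0}(t)/n^3)$. This factor is $1+O(U^{-1/2})$ in $L^2$. By Lemma 3.1, $\mathbb E[\Xi\mid\mathcal F_{r_0}]=\beta(1+O(U^{-0.1}))$ in $L^2$.

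We now apply Lemma 3.2. Let $W_t^*$ be $e^{-S_{r_0}(t)}$ times the indicator of the path conditions, relaxed by $O(1)$. Let $J_t=\int_{|x-t|\le n^3/H}|E_n(x)|dx$. We claim that
$$\mathbb E[W_t^*W_{t'}^*J_t^2J_{t'}^2]\lesssim e^{6s}\times\begin{cases}P^2,&|t-t'|\ge1,\\Pe^{\rho(t,t')-n'},&|t-t'|<1.\end{cases}$$
Majorize the indicators by $\Theta_t\Theta_{t'}$ in the first case, and by $\Theta_t\exp(S_{n'}(t')-S_{\rho(t,t')}(t'))$ in the second. These majorants have the means displayed in the two cases.

For each of the four variables $x$, let $a$ be the nearer of $t,t'$, and let $\rho=\rho(x,a)$. The path conditions give
$$|E_n(x)|\ll e^{n+b_\rho/2}e^{(S_n(x)-S^\circ_\rho(a))/2}.$$
Apart from $S_{r_0}$, the last factor lies on a branch disjoint from the paths of $t$ and $t'$. A step with exponent $2$ contributes $1$ in the tree rule. So by Hölder's inequality the four such factors cost only $\Lambda^{O(1)}$. Each integration in $x$ then gives $\lesssim\sum_{j\le s}e^{j+3(s-j)/2}\ll e^{3s/2}$. This proves the claim.

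Lemma 3.2 now bounds the variance by $\lesssim e^{6s}T(P^2+Pe^{-n'})\lesssim\beta^2e^{21s/4}/T$. This gives (4.4) when $C_1$ is large.

**Step 3: slow variation.** Cut $\mathcal I\cap(-\infty,\ell/2-\Delta]$ into $O(\Lambda^3)$ intervals $\mathcal B$ of length at most $e^{n'}\Lambda^{-2}$. Second moments have room $\ell/4$ throughout $\mathcal I$. Transfer, Lemma 3.1 and (4.2) give
$$\mathbb E_X[W_t|A_t'(u)|^2]\ll n^CPe^{-2n'}\sum_{j\le s}e^{2j+3(s-j)}\ll n^Ce^{-2n'}\beta_t.$$
The squared oscillation of $A_t$ on $\mathcal B$ is at most $|\mathcal B|\int_{\mathcal B}|A_t'|^2$. Use (4.4) at one point of each $\mathcal B$, and apply Markov's inequality. With probability $1-O(\Lambda^{-1/2})$, every $\mathcal B$ satisfies
$$\int_T^{2T}W_t\inf_{\mathcal B}|A_t|^2dt\ge\beta/10.\tag{4.5}$$

**Step 4: the central interval.** Suppose $U=\ell$. We prove (4.5) for $\mathcal B=[u_1,\ell/2+3]$, where $u_1=\ell/2-\Delta$. Here (4.4) is known only at $u_1$. The point is that most peaks are sharpened further by the primes beyond $\exp(e^{n'})$.

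Put $n''=n'+\lfloor\mathcal L/100\rfloor$, $v=(\log n)^2$ and $\delta=n^{-C_2}e^{-n'}$, with $C_2$ large. Cover $|x-t|\le n^{C_2}e^{-n'}$ by adjacent intervals $I$ of length $\delta$ and centre $t_I$. Let $\Omega_I$ be the event that
$$S_r(y)\ge S_{n'}(t)+v\quad\text{for some }n'\le r\le n''\text{ and }y\in I\cap\delta e^{n'-r}\mathbb Z.$$
Let $\Omega_0$ be the event that no $\Omega_I$ occurs. Then
$$|A_t(u_1)|^2\le2\inf_{\mathcal B}|A_t|^2+1_{\Omega_0}|A_t(u_1)|^2+2|\mathcal B|\sum_I1_{\Omega_I}\int_{\mathcal B}\big|\partial_u\big(e^{i(t-t_I)u}A_t(u)\big)\big|^2du.$$
Multiply by $W_t$. Replace the indicators by smooth majorants, and transfer with $M=\lfloor\Lambda^{1/50}\rfloor$. By Lemma 3.1 at level $n''$, the last two terms have mean
$$\ll\int\mathbb E\Big[W_t\mathfrak m_{n''}(x)\Big(1_{\Omega_0}+\Delta^2\sum_I1_{\Omega_I}(x-t_I)^2\Big)\Big]\varphi(H(x-t))^2dx,$$
with thresholds shifted by $O(1)$ and a negligible error. We split this into five parts.

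- For $\Omega_0$, the range $|x-t|>n^{C_2}e^{-n'}$ contributes $O(\beta_t/n)$, by (4.2).
- For $\Omega_0$ and the remaining $x$, the event $S_{n'}(x)<S_{n'}(t)-v$ contributes $O(n^Ce^{-v}\beta_t)$.
- In the rest of $\Omega_0$, (2.3) shows that $S_r(x)-S_{n'}(x)\le2v+O(1)$ for $n'\le r\le n''$. By tilting and (3.4), the contribution is $O(\beta_tv/\sqrt{\mathcal L})$.
- The terms with $|x-t_I|\le2\delta$ contribute $O(\Delta^2\delta^2\beta_t)=O(\beta_t/n)$.
- If $|x-t_I|>2\delta$, use $1_{\Omega_I}\ll e^{-v}\sum_{r,y}e^{S_r(y)-S_{n'}(t)}$. Apart from $O(\log n)$ steps, each exponential lies on a branch disjoint from the paths of $x$ and $t$. Inserting it in the proof of (4.2) costs $n^Ce^{n'-r}$, and there are $O(e^{r-n'})$ points $y$. As in Step 3, the total is $O(n^Ce^{-v}\beta_t)$.

The sum is $O(\beta_t(\log n)^{-3})$. Hence (4.5) holds for the central interval with probability $1-O((\log n)^{-3})$.

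**Step 5: the other frequencies.** Let $D=D_{3U/8,\,3U/5}$ and $c_t=f_t(t)/\varphi(0)$, so that $|c_t|\asymp1$. Put
$$\omega_t(x)=\big(f_t(x)-c_t\varphi(H(x-t))\big)1_{|x-t|\le n^3}.$$
By Lemma 2.1, for $u\in\mathcal I$,
$$g_t(u)=c_te^{itu}A_t(u)+B_t(u)+O(1),\qquad B_t(u)=\int D(x)\omega_t(x)e^{ixu}dx.\tag{4.6}$$
Since $\varphi$ is even, $f_t'\ll n$ and $H^2\ge e^{n'}$, we have $\omega_t(x)\ll ne^{-2b_\rho/3}$ with $\rho=\rho(x,t)$.

We bound $B_t$ in $L^4$ by a weighted form of the classical argument for $\Lambda(4)$ sets. Let
$$\varpi(x)=\min_{r_0\le r\le n'}\exp\Big(\tfrac12\big(S_{n'}(x)-S_r(x)\big)+\tfrac14(n'-r)\Big)\le1.$$
We claim that, with probability $1-O(1/U)$,
$$\int_0^{n^3}\varpi(y+x)\varpi(y-x)\,dx\le n^Ce^{-n'}\qquad(T/2\le y\le3T).\tag{4.7}$$
Take the $n$-th moment and transfer. Order the variables as $0=x_0<x_1<\dots<x_n$. Bound $\varpi(y\pm x_i)$ by its term $r=r_i$, where $r_i$ is $\lceil\log(n/(x_i-x_{i-1}))\rceil$ truncated to $[r_0,n']$. By (3.1), each cross term in (3.2) sums to $O(1/n)$. So the product has mean at most $C^n\prod e^{r_i-n'}$. Integrating over the differences bounds the moment by $(n^Ce^{-n'})^n$. Markov's inequality on a grid of $U^3$ points, together with (2.3), proves (4.7).

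Put $R_t^2=U^{-1}\int|D\omega_t|^2\varpi^{-1}dx$. Apply Cauchy–Schwarz with weight $\varpi$ to the convolution $(D\omega_t)*(D\omega_t)$. By Plancherel's theorem and (4.7),
$$\int_{\mathbb R}|B_t(u)|^4du\lesssim UR_t^4.\tag{4.8}$$

To estimate $R_t$, bound $1/\varpi$ by a sum over $r$, transfer, and use (1.2). In the $r$-th term insert
$$\Theta_t\exp\big(b_\rho-\tfrac12S^\circ_\rho(t)-\tfrac12S^\circ_{\min(r,\rho)}(t)\big),$$
which is $\gg1$ where $W_t\ne0$. This cancels the part of the path of $x$ before time $\rho$. Each later step up to $n'$ contributes $e^{-1}$. Indeed, it has either exponent $1$, or exponent $1/2$ and an extra factor $e^{-1/4}$. Hence
$$U^{-1}\mathbb E_X\big[W_t|D(x)|^2/\varpi(x)\big]\lesssim Pe^{\rho+b_\rho}.$$
With the bound for $\omega_t$, this gives $\mathbb E_X[W_t(1+R_t^2)]\lesssim P$. So with probability $1-O(1/\Lambda)$ we have $\int_T^{2T}W_t(1+R_t^2)dt\lesssim TP$.

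Compare this with (4.5) and (4.3). For each $\mathcal B$ there is a $t$ such that
$$e^{3s}(1+R_t^2)\lesssim\inf_{\mathcal B}|A_t|^2.$$
If $u\in\mathcal B$ and $|g_t(u)|\le1$, then (4.6) gives $|B_t(u)|\gg\inf_{\mathcal B}|A_t|$, because $C_0$ is large. By (4.8), such $u$ have measure $\lesssim Ue^{-6s}$. Sum over the $O(\Lambda^3)$ intervals. ∎

*Proof of Theorem 4.1.* By Lemma 2.1, $M_T(u)\le U^{O(1)}$. So (4.1) and Proposition 4.2 give $N(u)\ll nT$ outside a set of measure $\lesssim Ue^{-6s}$.

Apply this to $O(\log n)$ values $s_i$, running from $C_0\mathcal L$ to $\lfloor n/5\rfloor$ with $s_{i+1}\le1.1s_i$. For the last value the exceptional set has measure less than $1/2$. Every unit interval is then covered by three unexceptional ones, so the last bound holds on all of $[U/4-1,U/2+1]$. Consequently
$$\int_{U/4-1}^{U/2+1}N1_{N>K}\,du\lesssim\Lambda^{C_1}U\sum_ie^{(1.1\cdot21/4-6)s_i}.$$
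This is at most $U/\Lambda$ when $C_0$ is large. Sum over the dyadic values of $U$. The failure probabilities sum to $o(1)$. ∎

## 5. The local structure of $G$

Now take $U=\ell$, and change parameters to
$$\mathcal L=\lceil(\log n)^{20}\rceil,\quad\Lambda=e^{\mathcal L},\quad H=\ell/\Lambda,\quad n'=n-2\mathcal L,\quad\tau=\Lambda^{-50},$$
$$B=\mathcal L^3,\quad s=\mathcal L^4,\quad V=\mathcal L^5,\quad n_1=\lfloor\sqrt n\rfloor.$$
The symbol $\lesssim$ refers to the new $\Lambda$, and $K=\Lambda^{o(1)}$.

Let $\Phi\ge0$ be smooth and supported in $[-1,1]$, with $\sum_j\Phi(x-j)=1$. Choose $u_0$ uniformly from $\frac H8\mathbb Z\cap[4H,\ell/2-H]$. Then choose $u$ with density $\frac8H\Phi(8(u-u_0)/H)$. We write $\mathbf P,\mathbf E$ for this choice, with $\chi$ held fixed, and we put $D=D_{u_0,H}$. All products below have room $H$. By Plancherel's theorem,
$$\mathbf E\Big[\Big|\int F(t)e^{itu}dt\Big|^2\,\Big|\,u_0\Big]\ll\frac1H\int|F|^2.\tag{5.1}$$

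Divide $[\tau,\Lambda]$ into intervals $J$ of length $\asymp\tau$. Fill them with *cells* $\mathcal C$ of length $\asymp e^s/H$ and centre $t_{\mathcal C}$, separated by gaps of length $\asymp e^{s/2}/H$. Put
$$\theta(t)=\prod_{0\le r\le n'}\prod_\pm\eta\big(\pm(S_{n'}(t)-S_r(t))-B-(n'-r)^{2/3}\big),\qquad\lambda_{\mathcal C}=\prod_{n_1\le r\le n-2s}\eta\big(S_r(t_{\mathcal C})+V\big).$$
Call a cell *regular* if $\int_{\mathcal C}|D/E_{n'}|^21_{\theta>0}\,dt\le e^{3B}/\ell$. Let
$$a_{\mathcal C}=\int_{\mathcal C}D(t)\theta(t)e^{itu}dt$$
for regular cells, and $a_{\mathcal C}=0$ otherwise. A monomial in the $a_{\mathcal C}$ and $\overline{a_{\mathcal C}}$ is *balanced* if each $a_{\mathcal C}$ occurs as often as its conjugate. Using the coupling (2.4), define
$$\nu_0=\mathfrak m_{n'}(t;\mathbb X)\,dt,\qquad\nu=\sum_{\mathcal C}\lambda_{\mathcal C}(\mathbb X)^21_{\mathcal C}\,\nu_0.$$

**Proposition 5.1.** *Fix $k$. With probability $1-o(1)$, the following hold.*

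*(a) If $|f|+|f'|\le\Lambda(1+t)^{-20}$, then $\mathbf E|\int_0^\infty Dfe^{itu}dt-\sum f(t_{\mathcal C})a_{\mathcal C}|^2\le\Lambda^{-10}$.*

*(b) The sum of $|\mathbf E\,\Pi|$ over all unbalanced monomials $\Pi$ of degree at most $k$ is at most $e^{-s/5}$.*

*(c) For every $J$, the sum $Q_J=\sum_{\mathcal C\subset J}\lambda_{\mathcal C}^2|a_{\mathcal C}|^2$ is at most $\nu(J)+\Lambda^{-200}$ for all $u_0,u$. Also $\mathbf E|Q_J-\nu(J)|\le\Lambda^{-199}$.*

*(d) For $1\le T\le\Lambda$, we have $\mathbf E\sum_{t_{\mathcal C}\le T}(1-\lambda_{\mathcal C})|a_{\mathcal C}|^2+(\nu_0-\nu)([\tau,T])\le Tn^{-0.7}$.*

*Proof.* For both $\chi$ and $\mathbb X$ we may assume that
$$S_r(t)\le B,\qquad|E_r(0)|^2\le\mathcal Le^{3r/2}\qquad(r\le n',\ \tau/2\le t\le2\Lambda).\tag{5.2}$$
For the first bound, use $\mathbb Ee^{S_r(t)}\lesssim e^{-r}$ on a grid of mesh $e^{-r}/n$, together with (2.3). For the second, use $\mathbb E|E_r(0)|^{1/4}\ll e^{5r/32}$. Then transfer.

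**(a)** By (5.1), it suffices to bound the mean of $H^{-1}\int|D|^2$ over each discarded part. We transfer and use (1.2).

For $|x|\asymp e^{-r}$, (3.2) gives $\mathbb E|E_n(x)/E_r(0)|^2\ll e^{n-r}$. For $|x|\le e^{-n'}$ and $r=n'$, this mean is $\lesssim1$. By (5.2), the range $t\le\tau$ contributes $O(\Lambda\mathcal L\sqrt\tau)$. The range $t\ge\Lambda$ is controlled by the decay of $f$, using Lemma 2.1 beyond $\ell$. The gaps contribute $\lesssim e^{-s/2}$.

If $\theta(t)<1$, then $|S_{n'}-S_{n'-j}|>z:=B+j^{2/3}$ for some $j$. Chernoff's bound with exponent $\pm\min(1,z/2j)$, and the tree rule, show that this part contributes $\lesssim e^{-c\sqrt B}$.

The indicator of an irregular cell is at most $\ell e^{-3B}\int_{\mathcal C}|D/E_{n'}|^21_{\theta>0}$. For $t,t'\in\mathcal C$ and $\rho=\min(n',\lfloor\rho(t,t')\rfloor)$, we have $1_{\theta(t')>0}\ll e^{2B+S_{n'}(t')-S_\rho(t')}$. The tree rule gives
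$$\mathbb E_X\big[|D(t)|^2|D(t')/E_{n'}(t')|^21_{\theta(t')>0}\big]\lesssim e^{2B+\rho}.$$
So irregular cells contribute $\lesssim e^{-B}$. Finally, $f(t)-f(t_{\mathcal C})\ll\ell^{-1/2}$ on $\mathcal C$. Markov's inequality proves (a).

**(b)** Cut the cells along the grid $H^{-1}\mathbb Z$. On the piece of a regular cell next to a grid point $t$, Cauchy–Schwarz and (2.3) give $\int|D|\theta\ll e^{2B+S_{n'}(t)/2}$. This integral vanishes unless
$$|S_{n'}(t)-S_r(t)|\le B+(n'-r)^{2/3}+O(1)\qquad(r\le n').\tag{5.3}$$
The monomials of degree $k$ therefore contribute
$$\ll e^{2kB}\sum\Big(1+H\Big|\sum_i\epsilon_it_i\Big|\Big)^{-2}\prod_{i\le k}e^{S_{n'}(t_i)/2}.\tag{5.4}$$
The sum is over signs $\epsilon_i$ and grid points $t_i$ that satisfy (5.2) and (5.3) and form an unbalanced tuple.

Order the points so that each is as far as possible from its predecessors. For $i\ge2$, join $t_i$ to its nearest predecessor, and let $x_i$ be their difference. Put $x_1=t_1$. Then $|x_2|\ge|x_3|\ge\cdots$ and $\sum\epsilon_it_i=\sum c_ix_i$, where $c_i$ is the sum of the signs of $t_i$ and its descendants. Put $r_1=0$, and $r_i=\min(n',\lfloor\log^+(1/|x_i|)\rfloor)$ for $i\ge2$.

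If $c_1=0$, and $c_i=0$ for every edge between different cells, then the tuple is balanced. So there is a first $j$ with $c_j\ne0$. Because of the gaps, $h:=n'-r_j\ge s/3$.

Delete the edges $2,\dots,j-1$. Each $t_i$ with $i<j$ then lies in a separate component, whose signs sum to zero. So it has a partner $t_{i'}$ in that component, with $i'\ge j$ and $\rho(t_i,t_{i'})\ge r_j-O(1)$. We claim that
$$\prod_ie^{S_{n'}(t_i)/2}\le e^{O(B+h^{2/3})}\prod_ie^{S_{n'}(t_i)-S_{r_i}(t_i)}\prod_{i<j}e^{(S_{r_j}(t_{i'})-S_{r_j}(t_i))/2}.$$
To see this, use (5.3) at $r_j$ to replace the two factors of each pair by $e^{S_{n'}(t_i)}$ times the last displayed factor. Then use $S_{r_i}(t_i)\le B$. Unpaired points contribute at most $e^{B/2}$ each. The inserted factors with $i\ge j$ are $\gg e^{-B-h^{2/3}}$, by (5.3).

By the tree rule, the two products on the right together have mean $\lesssim\prod_ie^{r_i-n'}$. Fix $h$ and the tree. Summing the first factor of (5.4) over $x_j$ gives $O(1)$, since $c_j\ne0$. For each other $i$ we have $\sum_{x_i}e^{r_i-n'}\lesssim1$. So (5.4) has mean at most
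$$\sum_{h\ge s/3}e^{-h+O(B+h^{2/3})}\le e^{-s/4}.$$
Markov's inequality proves (b).

**(c)** Let $Q^0_J$ be defined like $Q_J$, without deleting irregular cells. First work in the model, with (1.2) truncated to $|x-t|\le n^3/H$. Put $Z_J(u)=\mathbb E[Q_J^0\mid\mathcal F_{3n_1}]$.

Let $\iota(x)$ indicate that $S_r(t_{\mathcal C})\le-V+O(1)$ for $n_1\le r\le n-2s$, where $\mathcal C$ is the cell nearest to $x$. Write $\rho=\min(n,\lfloor\rho(x,x')\rfloor)$. Lemma 3.2 and Cauchy–Schwarz in each cell give
$$\mathbb E|Q_J^0-Z_J|^2\le e^{O(s)}\iint\mathbb E\big[\iota(x)e^{2n+S_n(x)+S_n(x')}\big]\min(1,e^{\rho-3n_1})\,dx\,dx'.$$
The expectation is $\lesssim e^{2\rho}$, so the range $\rho\le n_1$ contributes $e^{O(s)-n_1}$. For $\rho>n_1$, insert $\exp(-V-S_{\min(\rho,n-2s)}(t_{\mathcal C}))$. The expectation is then at most $e^{\rho-V+O(s)}$. Hence
$$\mathbb E|Q^0_J-Z_J|^2\le e^{-V/2}.\tag{5.5}$$
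The same argument bounds $\mathbb E|\nu(J)-\mathbb E[\nu(J)\mid\mathcal F_{3n_1}]|^2$ by $e^{-V/2}$.

To compare the two conditional means, apply Lemma 3.1 at level $n'$ with
$$\omega(x)=\frac H{2\pi}\int_{\mathcal C}\theta(t)\varphi(H(x-t))e^{i(x-t)(u_0-u)}dt.$$
The kernel has integral $\psi((u-u_0)/H)=1$. Therefore
$$\big||\omega(x)|^2-1_{\mathcal C}(x)\big|\ll H\int|\theta(t)1_{\mathcal C}(t)-1_{\mathcal C}(x)|\,|\varphi(H(x-t))|\,dt.$$
This majorant does not depend on $u$ or $u_0$. As in (a), its integral against $\mathfrak m_{n'}$, summed over cells, has mean $\lesssim e^{-c\sqrt B}$. Take a net of mesh $He^{-4s}$ in $u$, which gives at most $e^{5s}$ triples $(J,u_0,u)$. With probability $1-o(1)$, we have $Z_J(u;\mathbb X)=\nu(J)+O(\Lambda^{-300})$ for all of them.

The function $Z_J(u)$ is an integral of smooth functions, each involving $O(n)$ values $\log E_r(t)$ with $r\le3n_1$. Insert cutoffs $\psi(n^{-3}\log|E_{3n_1}(x)|)$, which equal $1$ under (2.3). Then Lemma 2.3(a) transfers (5.5). Under (5.2), $Z_J(u)$ has Lipschitz constant $e^{O(n_1)}$ in these values. So (2.4) allows us to replace $Z_J(u;\chi)$ by $Z_J(u;\mathbb X)$.

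A union bound now gives $Q^0_J=\nu(J)+O(\Lambda^{-300})$ on the net. This extends to all $u$, because with probability $1-o(1)$,
$$\partial_uQ^0_J\ll e^{2s}H^{-2}\int_\tau^\Lambda|D|^2\le e^{3s}/H$$
for every $u_0$. Deleting irregular cells only decreases $Q_J^0$, and the mean decrease is $\lesssim e^{-B}$ by the proof of (a). This proves (c).

**(d)** Use (5.1), transfer, and Lemma 3.1 applied to (1.2). Both terms reduce to the mean of $\mathfrak m_{n'}(x)$ on the event that (5.2) holds and $S_r(x)\ge-V-1$ for some $r\in[n_1,n']$. The gaps are harmless, as in (a).

The event $S_B(x)<-V$ contributes $e^{O(B)-V}$. Otherwise, tilt and apply (3.4) before and after time $r$. The tilted probability is
$$\ll\sum_{n_1\le r\le n'}\frac{V^3}{r^{3/2}}\cdot\frac V{\sqrt{n'-r+1}}\ll V^4n^{-3/4}.$$
For $x\ge1$, the total mass of the tilt is $\ll(\log2x)^C=n^{o(1)}$. For $x\asymp e^{-j}<1$, insert $\mathcal Le^{3j/2}|E_j(0)|^{-2}\ge1$. The mass is then $O(\mathcal Lx^{-1/2})$, which is integrable. So the quantity in (d) has mean at most $Tn^{-3/4+o(1)}$. Apply Markov's inequality for the $O(\mathcal L)$ dyadic values of $T$. ∎

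## 6. Counting the zeros: proof of Theorem 1.2

**Theorem 6.1.** *Under the coupling (2.4), the number of zeros of $G$ in $[\frac12\log\ell,\ell/2]$ is $(\kappa(\mathbb X)/2+o(1))\ell$ in probability.*

*Proof.* Put $\sigma^2=n^{-1/2}$, and fix a large $T_0$. For $T=2^i\in[T_0,K]$ put $\xi=(\log T)^C$, with $C$ large. Let $\mathcal J$ be the set of integers $j\in[T,2T)$ with
$$\nu([j,j+1])\ge\sigma^2/\xi,\qquad\int|\varphi(t-j)|\,d\nu(t)\le\xi\sigma^2.$$
By Propositions 3.3 and 5.1(d) and Markov's inequality, we may assume that $|\mathcal J|\ge T/2$ for all these $T$. We may also assume that $\nu_0((0,T])\le T^{10}\sigma^2$ for all $T\ge T_0$. The probability discarded tends to $0$ as $X\to\infty$ and then $T_0\to\infty$.

We assume the conclusions of Theorem 4.1 and Proposition 5.1, letting $k$ grow slowly. By passing to a subsequence, we may suppose that $\mu_{n'}\to\mu$ almost surely on bounded intervals. Then $\sigma^{-2}\nu\to\mu$. From now on, $\chi$ is fixed.

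By Proposition 5.1(c), if $F\ge0$ and $F+|F'|\le\Lambda^3$, then
$$\sum F(t_{\mathcal C})\lambda_{\mathcal C}^2|a_{\mathcal C}|^2\le\int F\,d\nu+O(\Lambda^{-30}).\tag{6.1}$$
The reverse inequality holds outside a set of $\mathbf P$-probability $\Lambda^{-30}$. By Proposition 5.1(b), we may compute moments of fixed order after multiplying the $a_{\mathcal C}$ by independent uniform phases. In particular, for $f$ as in Proposition 5.1(a),
$$\mathbf E\Big|\int_0^\infty Dfe^{itu}dt\Big|^2\ll\sigma^2\sup_t(T_0+t)^{11}|f(t)|^2+\Lambda^{-10}.\tag{6.2}$$
Negative frequencies are handled by conjugation, and Lemma 2.1 lets us replace $L$ by $D$.

**The Gaussian limit.** For real $c_i$ and $x_i\in[0,1]$, put $f(t)=\gamma(t)\sum c_ie^{itx_i}$. By Proposition 5.1(a), (b) and (d),
$$\sigma^{-1}\sum c_iG(u+x_i)=2\sigma^{-1}\operatorname{Re}\sum f(t_{\mathcal C})\lambda_{\mathcal C}a_{\mathcal C}+o(1)$$
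in $L^2(\mathbf P)$. Insert the independent phases. By (6.1), the conditional variance is bounded and tends in probability to $2\int|f|^2d\mu$. The largest term tends to zero, by Proposition 5.1(c) and because $\mu$ has no atoms. So all moments converge to Gaussian moments.

By (6.2), the function $\sigma^{-1}G(u+\cdot)$ and its first two derivatives have bounded second moments. It therefore converges in law, in $C^1[0,1]$, to the stationary Gaussian process with covariance
$$2\pi\int\cos(t(x-x'))\operatorname{sech}(\pi t)\,d\mu(t).$$
Almost surely this process has only simple zeros, and none at $0$ or $1$. Hence $N(u)$ converges in law to its number of zeros. By Rice's formula, that number has mean $\kappa(\mathbb X)$.

**Uniform integrability.** For $T=2^i\in[T_0,K]$, we show that
$$\mathbf P(N(u)>CT\log T)\ll\xi^8\big(T^{-2}+n^{-1/5}T^{-1}\big).\tag{6.3}$$
Subharmonicity and (6.2) give $\mathbf EM_T^2\ll T^{13}\sigma^2$. So $M_T(u)\le T^8\sigma$ outside a set of probability $O(T^{-2})$. By (6.2) and Proposition 5.1(a), outside such a set we also have
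$$|g_j(u)-\widetilde g_j|\le\sigma T^{-2}\quad(j\in\mathcal J),\qquad\text{where}\quad\widetilde g_j=\sum f_j(t_{\mathcal C})a_{\mathcal C}.$$
In view of (4.1), it suffices to show that $\sum_{j\in\mathcal J}|\widetilde g_j|^2\gg T\sigma^2/\xi$, with failure probability as in (6.3).

Put $h_j=\sum f_j(t_{\mathcal C})\lambda_{\mathcal C}a_{\mathcal C}$ and $\mathcal K_{\mathcal C\mathcal C'}=\sum_{j\in\mathcal J}f_j(t_{\mathcal C})\overline{f_j(t_{\mathcal C'})}$. We have $|\widetilde g_j|^2\ge|h_j|^2+2\operatorname{Re}\big((\widetilde g_j-h_j)\overline{h_j}\big)$ and $\lambda_{\mathcal C}(1-\lambda_{\mathcal C})\ge0$. Therefore
$$\sum_{j\in\mathcal J}|\widetilde g_j|^2\ge\sum_{\mathcal C}\mathcal K_{\mathcal C\mathcal C}\lambda_{\mathcal C}^2|a_{\mathcal C}|^2-|\Sigma_1|-2|\Sigma_2|,$$
where
$$\Sigma_1=\sum_{\mathcal C\ne\mathcal C'}\mathcal K_{\mathcal C\mathcal C'}\lambda_{\mathcal C}\lambda_{\mathcal C'}a_{\mathcal C}\overline{a_{\mathcal C'}},\qquad\Sigma_2=\sum_{\mathcal C\ne\mathcal C'}\mathcal K_{\mathcal C\mathcal C'}(1-\lambda_{\mathcal C})\lambda_{\mathcal C'}a_{\mathcal C}\overline{a_{\mathcal C'}}.$$
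The diagonal sum is $\gg T\sigma^2/\xi$ outside a set of probability $\Lambda^{-30}$.

Let $F=\sum_{j\in\mathcal J}|f_j|$, so that $F\ll1$. By (6.1) and the definition of $\mathcal J$, we always have
$$\sum_{\mathcal C'}|\mathcal K_{\mathcal C\mathcal C'}|^2\lambda_{\mathcal C'}^2|a_{\mathcal C'}|^2\ll\xi\sigma^2F(t_{\mathcal C}).$$
After inserting independent phases, the conditional second moment of $\Sigma_1$ is thus $O(T\xi^2\sigma^4)$. Bonami's inequality gives $\mathbf E|\Sigma_1|^4\ll T^2\xi^4\sigma^8$. Proposition 5.1(d) gives $\mathbf E|\Sigma_2|^2\ll\xi\sigma^2Tn^{-0.7}$. Markov's inequality now proves (6.3).

Since $\log K=n^{o(1)}$, summing (6.3) gives
$$\mathbf E\big[N1_{CT_0\log T_0<N\le K}\big]\ll T_0^{-1/2}+o(1).$$
The same holds with any larger fixed number in place of $T_0$. With the Gaussian limit, this yields $\mathbf E[N1_{N\le K}]\to\kappa(\mathbb X)$.

The density of $u$ is $(2+o(1))/\ell$, except within $O(H)$ of $0$ and $\ell/2$, where it is smaller. Since $HK=o(\ell)$, Theorem 4.1 gives
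$$\int_{\frac12\log\ell-1}^{\ell/2+1}N(u)\,du=(\kappa(\mathbb X)/2+o(1))\ell.$$
Theorem 4.1 also shows that every subinterval of bounded length contains $o(\ell)$ zeros, so the endpoints do not matter. ∎

*Proof of Theorem 1.2.* Let $X<|d|\le2X$, $\chi=\chi_d$ and $w=e^{-u}$. For $\gamma(t)=\Gamma(\frac12+it)$, Mellin inversion gives
$$\frac{F_d(e^{-w})}{1-e^{-|d|w}}=\frac{e^{u/2}}{2\pi}G(u).$$
By the functional equation, $G(\log(|d|/\pi)-u)$ is the function $G(u)$ formed with one of the other two choices of $\gamma$. Apply Theorem 6.1 twice. The two ranges overlap in an interval of bounded length, and together they contain $(\kappa(\mathbb X)+o(1))\ell$ zeros.

There remain the ranges $w\ge\ell^{-1/2}$ and $w\le\pi\sqrt\ell/|d|$. Jensen's formula for $F_d(z)/z$ gives $O(\sqrt\ell\log\ell)$ zeros in the first. For the second, the Pólya–Vinogradov inequality gives $F_d(e^{-w})\ll\sqrt{|d|}\,e^{O(\sqrt\ell)}$ on the disc $|w|\le10\pi\sqrt\ell/|d|$. At $w=2\pi i/|d|$ this function is a Gauss sum, of modulus $\sqrt{|d|}$. Jensen's formula gives $O(\sqrt\ell)$ zeros.

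Thus $Z(d)/\log|d|-\kappa(\mathbb X)\to0$ in probability. For fixed $y$, (2.4) forces $\chi(p)=\mathbb X(p)$ for all $p\le y$ once $X$ is large. Also $\kappa_y(\mathbb X)\to\kappa(\mathbb X)$ in probability. Summing over dyadic ranges completes the proof. ∎

*Proof of Corollary 1.3.* For fixed $y$, the vector $(\chi_d(p))_{p\le y}$ converges in law to $(\mathbb Y(p))_{p\le y}$. The law of $\mathbb Y$ has density at most $\zeta(2)$ with respect to that of $\mathbb X$. So Proposition 3.3 holds for $\mathbb Y$, and the convergence in distribution follows from Theorem 1.2.

Suppose that $\kappa$ is almost surely equal to a constant $c$. Then the signed measure $(t^2-\pi^2c^2)\operatorname{sech}(\pi t)d\mu$ has total mass zero. Almost surely this remains true when any one $\mathbb Y(p)$ is reset to $0$, which multiplies $\mu$ by $|1-\mathbb Y(p)p^{-1/2-it}|^2$. Hence the cosine transform of the signed measure vanishes at $\log p$ whenever $\mathbb Y(p)\ne0$.

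This transform is bounded and holomorphic on $|\operatorname{Im}v|<3$. Since $\sum_{\mathbb Y(p)\ne0}p^{-\pi/6}=\infty$, the Blaschke condition forces it to vanish identically. This contradicts the full support of $\mu$. ∎
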